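# Non-vanishing of $p$-adic zeta values for a positive proportion of primes, and non-Wieferich primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each of $k=3,5,7$ we prove that $p\nmid B_{p-k}$ for a positive proportion of all primes $p$. Hence the $p$-adic zeta value $\zeta_p(k)$ is non-zero for a positive proportion of primes. Zagier's dimension conjecture for finite multiple zeta values follows in every weight up to $7$. The same argument shows, unconditionally, that $2^{p-1}\not\equiv1\pmod{p^2}$ for a positive proportion of primes.

## 1. Introduction

Furusho and Jafari [FJ] proved that $p$-adic multiple zeta values satisfy the generalized double shuffle relations. Together with $\zeta_p(2)=0$, these are expected to give all relations. Proving this in a given weight requires lower bounds, and the first one needed is $\zeta_p(k)\ne0$ for odd $k\ge3$.

By Coleman's formula (see [Fu]), $\zeta_p(k)=(1-p^{-k})^{-1}L_p(k,\omega^{1-k})$. Kummer's congruence then gives
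$$p^{-k}\zeta_p(k)\equiv-B_{p-k}/k\pmod p\qquad(p\ge k+2),\tag{1}$$
where $B_m$ is the $m$-th Bernoulli number. The family $Z(k)=(B_{p-k}/k)_p$ in $\mathcal A=\prod_p\mathbf F_p/\bigoplus_p\mathbf F_p$ is the finite zeta value of Kaneko and Zagier [KZ2].

### Previous results

* One has $\zeta_p(k)\neq0$ if $p$ is regular or $p-1$ divides $k-1$; see [Fu]. The infinitude of regular primes is open. For a few small $p$ and $k$, irrationality is known, starting with Calegari [Ca].
* Matsusaka [Ma] recently proved that at least one of $Z(3)$, $Z(5)$ is non-zero. This was the first proof that some finite multiple zeta value of positive weight is non-zero. To my knowledge, there was no specified $k$ for which $Z(k)\neq0$ was known, or for which $\zeta_p(k)\ne0$ was known for infinitely many $p$.
* The weight one analogue is the Fermat quotient $q_p(2)=(2^{p-1}-1)/p$. Assuming the $abc$ conjecture, Silverman [Si] showed that $q_p(2)\not\equiv0\pmod p$ for $\gg\log X$ primes $p\le X$. I know of no earlier unconditional proof that there are infinitely many such primes.

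### New results

The *lower density* of a set $S$ of primes is $\liminf_{X\to\infty}\#\{p\le X:p\in S\}/\pi(X)$.

**Theorem.** *Let $r$ be any rational number.*

**(a)** *For $k=3,5,7$, the set of primes with $B_{p-k}\not\equiv r\pmod p$ has lower density at least $\frac1{10},\frac1{15},\frac1{220}$ respectively.*

**(b)** *The set of primes with $q_p(2)\not\equiv r\pmod p$ has lower density at least $\frac1{140}$.*

**Corollary 1.** *For each of $k=3,5,7$, we have $v_p(\zeta_p(k))=k$ on a set of primes of positive lower density. For each $w\le7$ there is a set of primes of positive lower density for which the generalized double shuffle relations and $\zeta_p(2)=0$ imply all $\mathbf Q$-linear relations among $p$-adic multiple zeta values of weight $w$.*

**Corollary 2.** *None of $Z(3),Z(5),Z(7)$ lies in $\mathbf Q\subset\mathcal A$. The finite multiple zeta values of weights $1,\dots,7$ span spaces of dimensions $0,0,1,0,1,1,1$, as Zagier conjectured.*

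**Corollary 3.** *The non-Wieferich primes, defined by $2^{p-1}\not\equiv1\pmod{p^2}$, have positive lower density. So do the non-Wolstenholme primes, defined by $\binom{2p-1}{p-1}\not\equiv1\pmod{p^4}$.*

The estimates below do not reach $k\ge9$, and they do not settle the completeness of the double shuffle relations in higher weight.

### The method

Modulo $(p,q^p)$, the Eisenstein series of weight $p-k$ is
$$\frac{B_{p-k}}{2k}+\sum_{m\ge1}\sigma_{-k}(m)q^m .$$
Suppose the constant term is the reduction of a fixed rational number. Then one fixed rational series agrees modulo $p$, to order $p$, with a form in a space of dimension only about $p/12$. We build a non-zero determinant from this series and its derivatives. The gap between $p$ and $p/12$ makes it divisible by a high power of every prime in a long range, which is incompatible with its size.

The use of Eisenstein series to study their constant terms is Serre's [Se]. Eichler integrals were used in irrationality proofs by Beukers [Be] and Calegari [Ca]. Playing congruences at almost all primes against an archimedean bound goes back to Chudnovsky–Chudnovsky [CC] and Bost [Bo]. Our determinant estimate is in the spirit of Calegari–Dimitrov–Tang [CDT]. Its prototype is the Hankel determinant behind Atkin's polynomials [KZ1]. Matsusaka's theorem prompted this work but is not used.

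## 2. The auxiliary series

Write $q=e^{2\pi i\tau}$, $y=\operatorname{Im}\tau$, $\theta=q\,d/dq$ and $\sigma_s(m)=\sum_{d\mid m}d^s$. For even $w\ge2$ put
$$G_w=-\frac{B_w}{2w}+\sum_{m\ge1}\sigma_{w-1}(m)q^m,$$
and let $E_w$ be the multiple of $G_w$ with constant term $1$. We treat part (b) of the Theorem as the case $k=1$.

**Level one ($k=3,5,7$).** Put $\Gamma=SL_2(\mathbf Z)$ and
$$\kappa=12,\quad D=\eta^{24},\quad V=E_4^3,\quad Y_0=\sum_{m\ge1}\sigma_{-k}(m)q^m,\quad \xi_p=\frac{B_{p-k}}{2k}.$$
Signs play no role here. We set $M_w^\pm=M_w(SL_2(\mathbf Z))$ and $f^\pm=f$.

**Level two ($k=1$).** Let $\Gamma\subset SL_2(\mathbf R)$ be generated by $\Gamma_0(2)$ and $\tau\mapsto-1/(2\tau)$. Put $A=2E_2(2\tau)-E_2(\tau)$ and
$$\kappa=8,\quad D=\eta(\tau)^8\eta(2\tau)^8,\quad V=A^4,\quad Y_0=\sum_{m\ge1}\sigma_{-1}(m)(q^m-q^{2m}),\quad \xi_p=\frac{q_p(2)}4.$$
Let $M_w^\pm\subset M_w(\Gamma_0(2))$ be the eigenspaces of $f\mapsto(\sqrt2\,\tau)^{-w}f(-1/(2\tau))$. Then $A\in M_2^-$. For $f$ of level one and weight $w$, put $f^\pm=f(\tau)\pm2^{w/2}f(2\tau)\in M_w^\pm$.

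The following standard facts hold at both levels.

**(F1)** The forms $D=q+\cdots$ and $V=1+\cdots$ lie in $M_\kappa^+\cap\mathbf Z[[q]]$. The function $x=D/V$ has a single simple zero on the modular curve of $\Gamma$, so it generates the function field.

**(F2)** A non-zero element of $M_w^\pm$ vanishes to order at most $w/\kappa$ in $q$. Hence $\dim M_w^\pm\le w/\kappa+1$. This is the valence formula; at level two an element of $M_w^\pm$ has the same order at both cusps of $\Gamma_0(2)$.

**(F3)** Put $P=\theta D/(\kappa D)$. This is $E_2/12$ at level one and $(E_2(\tau)+2E_2(2\tau))/24$ at level two. For matrices in $\Gamma$,
$$(c\tau+d)^{-2}P\Big(\frac{a\tau+b}{c\tau+d}\Big)=P(\tau)+\frac{c}{2\pi i(c\tau+d)}.$$
It follows that $\theta f-wPf\in M^\pm_{w+2}$ for $f\in M_w^\pm$, and that $R:=\theta P-P^2\in M_4^+$. It also follows that a relation $\sum_jf_jP^j=0$ with $f_j\in M^\pm_{w-2j}$ forces all $f_j=0$.

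**(F4)** The series $\theta^kY_0$ differs by a constant from a form $\varphi\in M^-_{k+1}$, namely $G_{k+1}$ or $A/24$.

Fix $\xi\in\mathbf Q$ and put
$$Y=\xi+Y_0,\qquad N=k+3,\qquad S=\{p:\xi_p\equiv\xi\pmod p\}.$$
We must bound from below the density of the complement of $S$. All implied constants, and the meaning of "large $p$", depend only on $k$ and $\xi$.

For $0\le j\le k$ define
$$g_j=\sum_{i=0}^j\binom ji(k-i)!\,P^{j-i}\,\theta^iY .$$
Differentiate, using $\theta P=P^2+R$ and
$$(k-j-i)\binom ji+(k-i+1)\binom j{i-1}=(k-j)\binom{j+1}i .$$
The result is
$$\theta g_j-(2j-k)Pg_j=jRg_{j-1}+\begin{cases}(k-j)g_{j+1}&(j<k),\\ \theta\varphi&(j=k).\end{cases}\tag{2}$$

To equalize weights, define $N$ series in $\mathbf Q[[q]]$ by
$$u_1=G_{12}^+,\qquad u_2=G_{10}^+P,\qquad u_{3+j}=G^-_{11+k-2j}\,g_j\quad(0\le j\le k).$$
They converge for $|q|<1$. Let $\mathcal F_n$ be the set of series
$$F=V^n\sum_{i=1}^Na_i(x)u_i,\qquad a_i\in\mathbf Z[x],\quad\deg a_i\le n.$$
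Such a series can be written as
$$F=f+gP+\sum_{j=0}^kf_jg_j,\tag{3}$$
with $f\in M^+_{\kappa n+12}$, $g\in M^+_{\kappa n+10}$ and $f_j\in M^-_{\kappa n+11+k-2j}$. These forms are $p$-integral for large $p$. We attach to $F$ the polynomial $Q(X)=\sum_jf_jX^j$, and write $Q^{[l]}=Q^{(l)}/l!$.

**Lemma 1.** *Let $p$ be large and put $P^*=P(q)-pP(q^p)$. Let $g_l^0$ denote $g_l$ with $Y$ replaced by $Y_0$. For $F\in\mathcal F_n$,*
$$F-\sum_{l=0}^kp^{l-k}\,Q^{[l]}(P^*)\,g_l^0(q^p)\in\mathbf Z_p[[q]].$$
*The series $g_l^0(q^p)$ are $p$-integral modulo $q^{p^2}$.*

*Proof.* The series $Y-p^{-k}Y_0(q^p)$ is $p$-integral, because the subtraction removes the divisors that are multiples of $p$. Also
$$\sum_jf_jg_j=\sum_i(k-i)!\,Q^{[i]}(P)\,\theta^iY.$$
So $F$ differs by a $p$-integral series from
$$\sum_i(k-i)!\,Q^{[i]}(P)\,p^{i-k}(\theta^iY_0)(q^p).$$
Substituting $Q^{[i]}(P)=\sum_l\binom liQ^{[l]}(P^*)\,(pP(q^p))^{l-i}$ gives the formula. The last assertion holds because $Y_0$ is $p$-integral modulo $q^p$. ∎

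## 3. A non-zero determinant

We use Shidlovskii's lemma in the following form ([Sh, Ch. 3]; see also [BB]).

> Let $z_1,\dots,z_N\in\mathbf C[[x]]$ be convergent series, linearly independent over $\mathbf C(x)$, whose $\mathbf C(x)$-span is stable under $d/dx$. There is a constant $C$ such that $\operatorname{ord}_{x=0}\sum a_iz_i\le Nn+C$ for all $n$ and all polynomials $a_i$ of degree at most $n$, not all zero.

**Lemma 2.** *The series $z_i=u_iV^{-11/\kappa}\in\mathbf Q[[q]]=\mathbf Q[[x]]$ satisfy these hypotheses.*

*Proof.* *Independence.* The series have rational coefficients. A relation over $\mathbf C(x)$ therefore gives polynomials $a_i\in\mathbf Z[x]$, not all zero, with $F=0$ in (3). By Lemma 1,
$$0=p^kF\equiv k!\,Q(P)\,Y_0(q^p)\pmod{p,\ q^{p^2}}$$
for every large $p$. Since $Y_0(q^p)=q^p+\cdots$, each coefficient of $Q(P)$ is divisible by all sufficiently large primes. Thus $Q(P)=0$. By (F3) all $f_j$ vanish, and then $f=g=0$. Hence all $a_i=0$, a contradiction.

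*Stability.* Give the series $1$, $P$, $g_j$ the weights $0$, $2$, $2j+1-k$ and the signs $+,+,-$. Let $e$ be one of them, of weight $w$. Then $\theta e-(w-1)Pe$ equals $P$, $R$, or the right side of (2), respectively. Moreover
$$\theta\varphi=(\theta\varphi-(k+1)P\varphi)\cdot1+(k+1)\varphi\cdot P.$$
So $\theta e-(w-1)Pe$ is a combination of $1,P,g_0,\dots,g_k$ with modular coefficients. It has total weight $w+2$ and the same sign as $e$.

Each $u_i$ has total weight $12$ and sign $+$. By (F3), $\theta u_i-11Pu_i$ is therefore a combination of $u_1,\dots,u_N$ whose coefficients are meromorphic forms of weight $2$ for $\Gamma$. These coefficients lie in $\mathbf C(x)\,\theta x$. Since $\theta V/V=\kappa P-\theta x/x$, we conclude that $dz_i/dx=\theta z_i/\theta x$ lies in $\sum_j\mathbf C(x)z_j$. ∎

Take $C$ to be a non-negative integer, and put $L=Nn$ and $T=L+C$. Consider the $L$ series
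$$D^mV^{n-m}u_i\in\mathcal F_n\qquad(1\le m\le n,\ 1\le i\le N).\tag{4}$$
They have no constant term. By Lemma 2 they are linearly independent modulo $q^{T+1}$. So we can choose $1\le t_1<\dots<t_L\le T$ such that their coefficients at $q^{t_1},\dots,q^{t_L}$ form an invertible rational matrix $\Omega_n$. Its rows are indexed by the $t_\nu$ and its columns by the series (4).

## 4. The $p$-adic estimates

Let $p$ be large, with $p^2>T$. Split $\Omega_n$ into the block $\Omega'$ of rows with $t_\nu<p$ and the block $\Omega''$ of rows with $t_\nu\ge p$. Their numbers of rows are
$$L'=\min(p,L)+O(1),\qquad L''=(L-p)_++O(1),$$
where $a_+=\max(a,0)$. The block $\Omega'$ is $p$-integral.

Put $\varepsilon=\left(\frac2p\right)$. There are $p$-integral forms $H\in M^\varepsilon_{p-1}$, $H'\in M^\varepsilon_{p+1}$ and $h\in M^{-\varepsilon}_{p-k}$ such that
$$H\equiv1,\quad H'\equiv P\pmod p,\qquad h\equiv\xi_p+Y_0\pmod{p,\ q^p}.\tag{5}$$
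At level one take $E_{p-1}$, $E_{p+1}/12$ and $G_{p-k}$. At level two take $E_{p-1}^\varepsilon/2$, $E_{p+1}^\varepsilon/24$ and $G_{p-1}^{-\varepsilon}$.

The congruences follow from those of Fermat, Kummer and von Staudt. To check the constant term of $h$ at level two, write $\varepsilon2^{(p-1)/2}=1+pa$. Then $2a\equiv q_p(2)$ and $pB_{p-1}\equiv-1$. The constant term is therefore
$$\frac{pB_{p-1}\,a}{2(p-1)}\equiv\frac a2\equiv\frac{q_p(2)}4\pmod p.$$

**Lemma 3.** *If $p\in S$, every $L'\times L'$ minor of $\Omega'$ has valuation at least $(L'-n-p/\kappa)_+-O(1)$.*

*Proof.* We claim that modulo $(p,q^p)$ each $g_j$ is congruent to a $p$-integral form $h_j\in M^{-\varepsilon}_{p-k+2j}$. As $p\in S$, we can take $h_0=k!\,h$. For $j<k$ define
$$(k-j)h_{j+1}=\theta h_j-(p-k+2j)Ph_j-jRh_{j-1}.$$
Then $h_{j+1}$ is modular by (F3) and congruent to $g_{j+1}$ by (2). This proves the claim.

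Together with (5), the claim shows that each series (4) is congruent modulo $(p,q^p)$ to a $p$-integral form in $M^\varepsilon_{\kappa n+p+11}$. By (F2), the rank of $\Omega'$ modulo $p$ is at most $n+p/\kappa+O(1)$. The valuation of a maximal minor is at least $L'$ minus this rank. ∎

The next lemma holds whether or not $p\in S$.

**Lemma 4.** *Every $L''\times L''$ minor of $\Omega''$ has valuation at least*
$$-\sum_{s=1}^k\min\big(L'',\ s(n+kp/\kappa)\big)-O(1).$$

*Proof.* The matrix $p^k\Omega''$ is $p$-integral. We prove the following for $1\le s\le k$.

$(*)$ *Modulo $(p^s,q^{p^2})$, the set $p^k\mathcal F_n$ lies in a $\mathbf Z_p$-module generated by $\rho_s=s(n+kp/\kappa)+O(1)$ elements.*

This suffices. Since $\mathbf Z_p$ is a principal ideal domain, $(*)$ shows that the column module of $p^k\Omega''$ modulo $p^s$ is generated by at most $\rho_s$ elements. So at most $\rho_s$ elementary divisors of $p^k\Omega''$ have valuation less than $s$. Its maximal minors therefore have valuation at least $\sum_s(L''-\rho_s)_+$. Subtracting $kL''$ gives the lemma.

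At level two we have $k=s=1$. By Lemma 1 and (5), $pF\equiv(f_0H+f_1H')\,Y_0(q^p)$. The first factor lies in $M^{-\varepsilon}_{\kappa n+p+11}$, so $(*)$ follows from (F2).

At level one, write $M_w(\mathbf Z_p)$ for the module of forms with coefficients in $\mathbf Z_p$. We first establish an expansion of Katz type:
$$P^*\equiv\sum_{i=0}^{k-1}\frac{p^i\,b_i}{H^{i+1}}\pmod{p^k},\qquad b_i\in M_{2+(i+1)(p-1)}(\mathbf Z_p).\tag{6}$$

Put $G_w^*=G_w(q)-p^{w-1}G_w(q^p)$, so that $P^*=-2G_2^*$. Let $\nabla$ be the forward difference operator on sequences indexed by $a\ge0$. The $i$-th differences of $a\mapsto G^*_{2+a(p-1)}$ are divisible by $p^i$. For the non-constant terms this follows from $p^i\mid(d^{p-1}-1)^i$ for $p\nmid d$. For the constant term it is the higher Kummer congruence, valid because $p-1\nmid2$ (see [Wa, Thm. 7.10]).

The sequence $H^{-a}$ has the same divisibility property. By the Leibniz rule for differences, so does
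$$X_a=H^{-a}G^*_{2+a(p-1)}.$$
The identity $1=(1+\nabla)\sum_{i<k}(-\nabla)^i+(-\nabla)^k$ now gives
$$X_0\equiv\sum_{i<k}(-1)^i(\nabla^iX)_1\pmod{p^k}.$$
For $a\ge1$ we may replace $G^*_{2+a(p-1)}$ by $G_{2+a(p-1)}$, as they agree modulo $p^p$. Then $H^{i+1}(\nabla^iX)_1$ becomes a form of weight $2+(i+1)(p-1)$ that is divisible by $p^i$. This proves (6).

The polynomial $Q^{[l]}$ has degree at most $k-l$. Its coefficient of degree $d$ has weight $w_l-2d$, where $w_l=\kappa n+11+k-2l$. For $l<s$, it follows from (6) that $Q^{[l]}(P^*)$ lies modulo $p^{s-l}$ in
$$H^{-e_l}M_{w_l+e_l(p-1)}(\mathbf Z_p),\qquad e_l=(k-l)+(s-l-1).$$
This module has rank at most $n+e_lp/\kappa+O(1)$. By Lemma 1,
$$p^kF\equiv\sum_{l<s}p^l\,Q^{[l]}(P^*)\,g_l^0(q^p)\pmod{p^s,\ q^{p^2}},$$
and the series $g_l^0(q^p)$ do not depend on $F$. Since $\sum_{l=0}^{s-1}e_l=sk$, we obtain $(*)$. ∎

For $t\ge0$ define two continuous functions of compact support:
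$$\gamma(t)=\Big(\min(t,N)-1-\frac t\kappa\Big)_+,\qquad \delta(t)=\sum_{s=1}^k\min\Big((N-t)_+,\ s\Big(1+\frac{kt}\kappa\Big)\Big).$$

**Proposition 5.** *As $n\to\infty$,*
$$\log|\det\Omega_n|\ \ge\ n\sum_{p\in S}\gamma(p/n)\log p\ -\ n^2\int_0^\infty\delta(t)\,dt\ -\ o(n^2).$$

*Proof.* The denominators of the entries divide a fixed multiple of $\operatorname{lcm}(1,\dots,T)^k$. So $v_p(\det\Omega_n)\log p\ge-O(n\log n)$ for every $p$. In the identity
$$\log|\det\Omega_n|=\sum_pv_p(\det\Omega_n)\log p,$$
the primes $p\le\sqrt T$ therefore contribute at least $-O(n^{3/2}\log n)$. For large $n$, the primes $p>\kappa Nn$ contribute non-negatively, and $\gamma(p/n)=0$ for them.

For the remaining primes, take the Laplace expansion along the rows of $\Omega'$. Lemmas 3 and 4 give
$$v_p(\det\Omega_n)\ge\mathbf 1_{p\in S}\;n\gamma(p/n)-n\delta(p/n)-O(1).$$
Multiply by $\log p$ and sum. By the prime number theorem, $\sum_p\delta(p/n)\log p\sim n\int\delta$, and the error terms total $O(n)$. ∎

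## 5. The archimedean estimate

For $\mu>0$ put
$$b(\mu)=\max_{y>0}\Big(\frac\kappa2\log y-2\pi\mu y\Big)=\frac\kappa2\log\frac{\kappa}{4\pi e\mu}.$$
The maximum is attained at $y=\kappa/(4\pi\mu)$.

**Lemma 6.** *There is a step function $\lambda$ on $(0,1]$ with $\int_0^1\lambda\le0.48$ such that, for all $\tau$ and all $0<\mu\le1$,*
$$\frac\kappa2\log y+\mu\log|D(\tau)|+(1-\mu)\log|V(\tau)|\le b(\mu)+\lambda(\mu).\tag{7}$$

*Proof.* We use the following constants.

| | $y_1$ | $y_2$ | $\alpha$ | $\beta$ |
|---|---|---|---|---|
| level one | $\sqrt3/2$ | $2/\sqrt3$ | $0.48$ | $0.11$ |
| level two | $1/2$ | $1$ | $0.18$ | $0.38$ |

The left side of (7) is $\Gamma$-invariant, and every orbit contains a point with $y\ge y_1$. So we assume $y\ge y_1$.

The series
$$E_4=1+240\sum_m\sigma_3(m)q^m,\qquad A=1+24\sum_m\Big(\sum_{d\mid m,\ d\text{ odd}}d\Big)q^m$$
have positive coefficients. Hence $|V(\tau)|\le V(iy)$, and $V(iy)$ decreases with $y$. They give $E_4(2i/\sqrt3)<1.171$ and $A(i)<1.045$, so $\log V(iy_2)<\alpha$.

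The product expansions bound $\log|D/q|$ by
$$\frac{24|q|}{1-|q|}\quad\text{(level one)},\qquad\frac{8|q|}{1-|q|}+\frac{8|q|^2}{1-|q|^2}\quad\text{(level two)}.$$
This is less than $\beta$ for $y\ge y_1$, and less than $0.02$ for $y\ge y_2$. So for $y\ge y_2$ the left side of (7) is at most $b(\mu)+\alpha$.

Now let $y_1\le y\le y_2$. The function $y^2E_4(iy)$, respectively $yA(iy)$, is convex on this interval, since each term of its expansion is. By modularity it takes the same value at both endpoints. Hence
$$y^{\kappa/2}|V(\tau)|\le y_2^{\kappa/2}e^\alpha,\qquad\text{and also}\qquad y^{\kappa/2}|D(\tau)|\le e^{b(1)+\beta}.$$
The left side of (7) therefore exceeds $b(\mu)$ by at most
$$\mu\beta+(1-\mu)\Big(\frac\kappa2\log y_2+\alpha-b(1)\Big)+\frac\kappa2\log\mu .$$

At level one this is at most $7.62-7.51\mu+6\log\mu$. The maximum, at $\mu=6/7.51$, is less than $0.28$. We take $\lambda=0.48$.

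At level two it is at most $5.99-5.61\mu+4\log\mu$. The maximum, at $\mu=4/5.61$, is less than $0.64$. For $\mu\le0.4$ the value is less than $0.09$. We take $\lambda=0.18$ on $(0,0.4]$ and $\lambda=0.64$ on $(0.4,1]$, so that $\int\lambda=0.456$. ∎

**Proposition 7.** *We have*
$$\log|\det\Omega_n|\le Jn^2+O(n\log n),\qquad J=\frac\kappa2N\log N+0.48N.$$

*Proof.* For $1\le t\le T$, estimate the coefficient of $q^t$ in $D^mV^{n-m}u_i$ by Cauchy's inequality on the line $y=\kappa n/(4\pi t)$. These values of $y$ are bounded below by a positive constant, so $u_i=O(1)$ there. By Lemma 6, the coefficient is
$$O\Big(\exp\big(n\,[\,b(m/n)+\lambda(m/n)-b(t/n)\,]\big)\Big).$$
Expanding the determinant into its $L!$ terms gives
$$\log|\det\Omega_n|\le\frac{\kappa n}2\log\frac{t_1\cdots t_L}{(n!)^N}+Nn\sum_{m=1}^n\lambda(m/n)+O(n\log n).$$
It remains to note that $t_1\cdots t_L\le T!\le T^CN^L(n!)^N$ and $\sum_m\lambda(m/n)\le0.48n+O(1)$. ∎

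## 6. Proofs of the results

**Proof of the Theorem.** The graph of $\gamma$ is a triangle of height $\gamma_{\max}=N-1-N/\kappa$ over the interval $[\kappa/(\kappa-1),\ \kappa(N-1)]$. Direct integration gives
$$\int\gamma=\frac{\big((\kappa-1)N-\kappa\big)^2}{2(\kappa-1)},\qquad\int\delta=\frac{kN^2}2-\sum_{s=1}^k\frac{(N-s)^2}{2(1+ks/\kappa)}.$$
Put $c_k=\int\gamma-\int\delta-J$. In the table, $\int\gamma$ is rounded down, while $\int\delta$ and $J$ are rounded up.

| $k$ | $\kappa$ | $N$ | $\int\gamma$ | $\int\delta$ | $J$ | $c_k\ge$ | $\kappa(N-1)\gamma_{\max}$ |
|---|---|---|---|---|---|---|---|
| 1 | 8 | 4 | 28.57 | 4.00 | 24.11 | 0.46 | 60 |
| 3 | 12 | 6 | 132.54 | 36.10 | 67.39 | 29.05 | 270 |
| 5 | 12 | 8 | 262.54 | 122.88 | 103.66 | 36.00 | 532 |
| 7 | 12 | 10 | 436.54 | 289.49 | 142.96 | 4.09 | 882 |

By the prime number theorem, $\sum_p\gamma(p/n)\log p\sim n\int\gamma$. Comparing Propositions 5 and 7, we obtain
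$$\sum_{p\notin S}\gamma(p/n)\log p\ge(c_k-o(1))\,n.$$
Only primes $p\le X:=\kappa(N-1)n$ contribute, each by at most $\gamma_{\max}\log X$. Hence
$$\#\{p\le X:p\notin S\}\ge\Big(\frac{c_k}{\kappa(N-1)\gamma_{\max}}-o(1)\Big)\frac X{\log X}.$$
This holds for all large $n$, so it bounds the lower density. For $k=1,3,5,7$ the constant exceeds $\frac1{140},\frac1{10},\frac1{15},\frac1{220}$ respectively. Taking $\xi=r/(2k)$ gives (a), and taking $\xi=r/4$ gives (b). ∎

**Proof of Corollary 1.** The first assertion follows from (1) and part (a) with $r=0$.

In weights at most $7$, the generalized double shuffle relations reduce every multiple zeta value to a polynomial in $\zeta(2),\zeta(3),\zeta(5),\zeta(7)$ (see [IKZ]). They hold $p$-adically by [FJ]. With $\zeta_p(2)=0$, they leave nothing in weights $1,2,4$. In weights $3,5,6,7$ they leave the single generator $\zeta_p(3)$, $\zeta_p(5)$, $\zeta_p(3)^2$, $\zeta_p(7)$ respectively. Whenever this generator is non-zero, there is no further relation in that weight. ∎

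**Proof of Corollary 2.** The first assertion is immediate from part (a). The finite multiple zeta values of weights $1,2,4$ vanish. Those of weights $3,5,6,7$ span $\mathbf QZ(3)$, $\mathbf QZ(5)$, $\mathbf QZ(3)^2$, $\mathbf QZ(7)$ respectively (see [Ho], [KZ2]). These generators are non-zero by part (a). ∎

**Proof of Corollary 3.** Take $r=0$ in the Theorem. A prime $p\ge11$ is a Wolstenholme prime exactly when $p\mid B_{p-3}$ (see [Mc]). ∎
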